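\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{claim}[thm]{Claim}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{examples}[thm]{Examples}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\ag}{ag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}

\title{Universal Graphs for Bounded Density -- Optimal and Spanning}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The density of a graph is the largest ratio of edges to vertices among its subgraphs. Alon, Dodson, Jackson, McCarty, Nenadov and Southern conjectured that for every rational $d>1$ some graph with $O(n^{2-1/d})$ edges contains all $n$-vertex graphs of density at most $d$. We prove this conjecture, with a host graph that has exactly $n$ vertices. The proof extends to $r$-uniform hypergraphs, where $O(n^{r-1/d})$ edges suffice for every rational $d>1/(r-1)$. We also construct, for rational $d>1$, a graph with $O(n^d)$ vertices that contains all $n$-vertex graphs of density at most $d$ as induced subgraphs. All these bounds are tight up to constant factors. The hosts are built from graph products related to the polygraphs of Chapman, Linial and Peled.
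\end{abstract}

\maketitle

\section{Introduction}

Universal graphs are a classical subject of extremal combinatorics, with roots in circuit design. A graph is \emph{universal} for a family if it contains every member of the family as a subgraph, and one wants such a graph to have few edges. A graph with few edges has few subgraphs, so the size of the family yields a lower bound. The question of this article is whether that counting bound is attained for the family of all sparse graphs, with no restriction on their degrees.

Our tool has a relative in the study of local and global expansion. Chapman, Linial and Peled \cite{CLP} associate with a graph $G$ and a multiset $S$ of $a$ integers the \emph{polygraph} $G_S$. Its vertices are the $a$-tuples of vertices of $G$, and two tuples are adjacent when their coordinatewise distances form $S$ in some order. Since the order may change from edge to edge, $G_S$ can have far richer subgraphs than $G$. To find a triangle in $G_S$ it suffices to fill a table with one row per edge, so that every row is a rearrangement of $S$ and every column can be realized in $G$ \cite[Claim 3.4]{CLP}. We fill a similar table with an arbitrary sparse graph in place of the triangle. We also describe the edges of a hypergraph through their \emph{centers}, as is done for triangles in \cite[Section 3.3]{CLP}.

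\subsection*{Preliminaries, main results and organization}

An $r$-graph is an $r$-uniform hypergraph, $r\ge2$. Constants in $O(\cdot)$ and $\Omega(\cdot)$ may depend on fixed parameters such as $r$ and $d$, but never on $n$.

\begin{defin}
The \emph{density} of an $r$-graph $H$ is the maximum of $|E(H[U])|/|U|$ over all nonempty $U\subseteq V(H)$. We write $\mathcal H(n,r,d)$ for the family of $n$-vertex $r$-graphs of density at most $d$.
\end{defin}

\begin{examples}\label{known}
These are the best earlier bounds that we know of.
\begin{enumerate}
\item Graphs of maximum degree $\Delta\ge3$ have density at most $\Delta/2$. Alon and Capalbo \cite{AC08} found universal graphs for them with the optimal $O(n^{2-2/\Delta})$ edges. For a host with exactly $n$ vertices their bound is $O(n^{2-2/\Delta}\log^{4/\Delta}n)$ \cite{AC07}.
\item Graphs of degeneracy $\Delta\ge2$ have density at most $\Delta$. Alon asked how many edges a universal graph for them needs. Allen, B\"ottcher and Liebenau \cite{ABL} proved a lower bound $\Omega(n^{2-1/\Delta})$ and matched it up to a polylogarithmic factor.
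\item For $r\ge3$, the $r$-graphs of maximum degree $\Delta\ge2$ have density at most $\Delta/r$, and the counting bound is $\Omega(n^{r-r/\Delta})$. Hetterich, Parczyk and Person \cite{HPP} attained it in several cases, including even $r$. In general, Nenadov \cite{Nen} attained it up to a factor of $\log^{r/\Delta}n$.
\item Alon, Dodson, Jackson, McCarty, Nenadov and Southern \cite{ADJ} constructed a universal graph for all of $\mathcal H(n,2,d)$ with $O(n^{2-1/(\lceil d\rceil+1)})$ edges. They conjectured that $O(n^{2-1/d})$ edges suffice for every rational $d>1$. When the degrees are bounded as well, they proved this for integral $d$ and came within a factor of $n^{o(1)}$ for rational $d$.
\end{enumerate}
\end{examples}

Our main result proves the conjecture in (4), and removes the logarithmic factors from (1), (2) and (3).

\begin{thm}\label{main}
Let $r\ge2$ and let $d>1/(r-1)$ be rational. For every $n$ there is an $r$-graph with exactly $n$ vertices and $O(n^{r-1/d})$ edges that is universal for $\mathcal H(n,r,d)$.
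\end{thm}

The strict inequality is needed: for $r=2$ and $d=1$, trees alone force $\Omega(n\log n)$ edges \cite{CG}.

A graph is \emph{induced-universal} for a family if it contains every member as an induced subgraph. Here one minimizes the number of vertices. The optimal order is $n^{\Delta/2}$ for maximum degree $\Delta$, by Alon and Nenadov \cite{AN}. It is $n^{\Delta}$ for arboricity $\Delta$, by Alstrup, Dahlgaard and Knudsen \cite{ADK}. Our method handles fractional exponents and unbounded degrees together.

\begin{thm}\label{induced}
Let $d>1$ be rational. For every $n$ there is a graph with $O(n^d)$ vertices that is induced-universal for $\mathcal H(n,2,d)$.
\end{thm}

Products in which two tuples are adjacent when they are close in enough coordinates were used for universality before \cite{CLP}, by Alon and Capalbo, and later in \cite{ADJ,Nen}. Covering the guest by pseudoforests through Edmonds' theorem is taken from \cite{ADJ,Nen}. The products that give the nearly optimal bounds in these works have an expander as their base. Our base is the ancestor relation of a binary tree, and separators are stored at its inner nodes, as in the work of Bhatt, Chung, Leighton and Rosenberg \cite{BCLR}. The new step is to choose one hierarchy of separators for all the coordinates, and then to refine the coordinates in turn, one bit at a time. Both the cost of the separators and the rounding errors then form convergent geometric series.

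In Section \ref{sec:lower} we check that both theorems are tight. In Section \ref{sec:poly} we introduce our polygraphs and prove a general placement theorem for them. Section \ref{sec:centers} derives a universal $r$-graph with $O(n)$ vertices, and Section \ref{sec:span} reduces their number to $n$, proving Theorem \ref{main}. Theorem \ref{induced} is proved in Section \ref{sec:labels}. We end with a few open questions.

\section{The size of universal graphs - Lower bounds}\label{sec:lower}

The argument counts lifts, as in \cite{ADJ}. We include it to cover our whole range of parameters.

\begin{prop}
Let $d>1/(r-1)$ be rational and let $n$ be large. Every universal $r$-graph for $\mathcal H(n,r,d)$ has $\Omega(n^{r-1/d})$ edges. For $r=2$, every induced-universal graph for this family has $\Omega(n^d)$ vertices.
\end{prop}

\begin{proof}
Write $d=p/q$ with $q\ge r$. For integers $0\le v<q$ and $0\le i<p$, let $y(v,i)$ be the length of $[v,v+1)\cap[i/d,(i+1)/d)$. Then $\sum_v y(v,i)=1/d$ and $\sum_i y(v,i)=1$. Since $1/d<r-1$, there is an $r$-set $R_i\subseteq\{0,\dots,q-1\}$ that contains every $v$ with $y(v,i)>0$.

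Let $t=\lfloor n/q\rfloor$. A \emph{lift} specifies, for each $i$, a partition of $R_i\times[t]$ into $t$ blocks, each of which projects bijectively onto $R_i$. There are $(t!)^{(r-1)p}$ lifts. The blocks of a lift form an $r$-graph on $qt$ points, none of them isolated. Let every point over $v$ pay $y(v,i)$ to its block in the $i$-th partition. Each point pays $1$ in total and each block receives $1/d$, so this $r$-graph has density at most $d$. Adding isolated vertices makes it a member of $\mathcal H(n,r,d)$.

Suppose that all these $r$-graphs embed in a host with $M$ edges. A lift is determined by $p$ sets of $t$ host edges, together with a bijection from the vertices they cover to the $qt$ points. Hence
\[
(t!)^{(r-1)p}\le\binom Mt^p(qt)!\le\Big(\frac{M^t}{t!}\Big)^p(qt)^{qt},
\]
and $M\ge(t/3)^r(qt)^{-1/d}=\Omega(n^{r-1/d})$.

Now let $r=2$ and consider an induced-universal graph with $N$ vertices. The graph of a lift is determined by the images of the $qt$ points. The lift is then determined by listing, for each of its at most $pt$ edges, the partitions that contain it. Thus $(t!)^p\le N^{qt}2^{p^2t}$, and $N=\Omega(n^d)$.
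\end{proof}

\section{The Prefix Polygraph}\label{sec:poly}

This section describes the product that underlies all our hosts. Its embedding property, Theorem \ref{place}, is proved at the end of the section.

Fix an integer $a\ge4$. Two binary words are \emph{comparable} if one is a prefix of the other, equality included. For $k\ge0$, the \emph{prefix graph} $P_k$ has as vertices the binary words of length at most $k$, and distinct comparable words are adjacent.

\begin{defin}
An \emph{address} of \emph{level} $j\in\{0,\dots,k\}$ is a tuple $\bar x=(x_1,\dots,x_a)$ of binary words, each of length $k-j$. We write $\lev(\bar x)=j$. The \emph{agreement} $\ag(\bar x,\bar z)$ of two addresses is the number of indices $i$ for which $x_i$ and $z_i$ are comparable.

Given a constant $C\ge1$, a \emph{slot} is a pair $(\bar x,s)$, where $\bar x$ is an address and $s$ is an integer with $1\le s\le C2^{\lev(\bar x)/2}$. Levels and agreements of slots are those of their addresses.
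\end{defin}

In the language of \cite{CLP}, the relation $\ag\ge\alpha$ is the union of the polygraphs $(P_k)_S$ over all $S$ with at least $\alpha$ entries in $\{0,1\}$, restricted to addresses. The regularity and girth assumptions made there are dropped. Note that there are $2^{a(k-j)}$ addresses of level $j$.

\begin{claim}\label{count}
Let $\bar z$ be an address of level $j$. The following bounds hold with constants that depend only on $a$ and $C$.
\begin{enumerate}
\item For an integer $0\le\alpha<a$, there are $O(2^{(a-\alpha)k})$ slots $\sigma$ with $\lev(\sigma)\ge j-1$ and $\ag(\sigma,\bar z)\ge\alpha$.
\item There are $O(2^{j/2})$ slots $\sigma$ with $|\lev(\sigma)-j|\le1$ and $\ag(\sigma,\bar z)=a$.
\item The total number of slots is $O(2^{ak})$.
\end{enumerate}
\end{claim}

\begin{proof}
If $h\ge j-1$, then a word of length $k-j$ is comparable with at most two words of length $k-h$. So for $0\le\alpha\le a$, the number of slots of level $h$ whose agreement with $\bar z$ is at least $\alpha$ is at most
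\[
\binom a\alpha2^\alpha\cdot2^{(a-\alpha)(k-h)}\cdot C2^{h/2}.
\]
For $\alpha<a$ this decreases geometrically in $h$, which gives (1). For (2), take $\alpha=a$ and sum over three values of $h$. Part (3) is the case $\alpha=j=0$ of (1).
\end{proof}

A \emph{demand} on a simple graph $B$ is a function $\alpha\colon E(B)\to\{0,\dots,a\}$ such that
\begin{equation}\label{demand}
\sum_{f\in E(B[X])}\alpha(f)\le a|X|\qquad\text{for every }X\subseteq V(B).
\end{equation}
To verify \eqref{demand}, it suffices to split each $\alpha(f)$ into nonnegative charges to the two ends of $f$, so that no vertex is charged more than $a$.

\begin{thm}\label{place}
For every $a\ge4$ and $\theta\ge1$ there is $C\ge1$ such that for every $n\ge C$ there is $k\ge0$ with $n/C\le2^{ak}\le n$ and with the following property. Let $B$ be a graph with at most $\theta n$ vertices, $\alpha$ a demand on $B$, and $U\subseteq V(B)$ a set of size $n$. Let $D$ be a digraph on $V(B)$ with out-degrees at most $a$. Then there is an injection $\varphi$ from $V(B)$ to the slots such that
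\begin{enumerate}
\item $\ag(\varphi(u),\varphi(v))\ge\alpha(uv)$ for every edge $uv$ of $B$;
\item $\lev(\varphi(v))\ge\lev(\varphi(u))-1$ for every arc $u\to v$ of $D$;
\item $\varphi(U)$ contains the slot $(\bar x,1)$ for every address $\bar x$ of level $0$.
\end{enumerate}
\end{thm}

We fix the constants now. Let $\beta=a-\frac12$ and $\eta=\frac1{2\theta}$. For $j\ge1$ put
\[
c_j=c\,2^{-j/4},\qquad T_j=\frac{9\cdot2^{\beta j}}{c_j}=\frac9c\,2^{(a-1/4)j},
\]
where $c>0$ is determined by $a\sum_{j\ge1}c_j=\eta$. Let
\begin{equation}\label{constants}
K=\sum_{j\ge1}\frac{8T_j}{2^{a(j-1)}}<\infty,\qquad C=2\theta\cdot2^a(2K+2)+K.
\end{equation}
For $n\ge C$, let $k\ge0$ be the integer for which
\begin{equation}\label{choicek}
2K+2\le\frac n{2^{ak}}<2^a(2K+2).
\end{equation}
Then $n/C\le2^{ak}\le n$. For the rest of the section $B,\alpha,U,D$ are as in the theorem, and $V=V(B)$.

\subsection{The table}
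We first decide in which coordinates the ends of each edge will agree. A \emph{pseudoforest} is a graph in which every component has at most one cycle.

\begin{claim}\label{table}
There are pseudoforests $F_1,\dots,F_a\subseteq B$ on the vertex set $V$ such that every edge $f$ of $B$ lies in exactly $\alpha(f)$ of them.
\end{claim}

\begin{proof}
Edmonds' theorem \cite{Edm} states that the ground set of a matroid can be partitioned into $a$ independent sets if $|A|\le a\cdot\rank(A)$ for every subset $A$. The pseudoforests in $B$ are the independent sets of the bicircular matroid. There the rank of an edge set is the sum, over its components $Q$, of $\min(|E(Q)|,|V(Q)|)$.

Replace every element $f$ of this matroid by $\alpha(f)$ parallel elements. An independent set contains at most one of these copies. A connected subgraph $Q$ accounts for at most $a|E(Q)|$ copies since $\alpha\le a$, and for at most $a|V(Q)|$ copies by \eqref{demand}. So Edmonds' condition holds.
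\end{proof}

\subsection{The levels}
A function $\ell\colon V\to\{0,\dots,k\}$ is \emph{admissible} if $\ell(v)\ge\ell(u)-1$ for every arc $u\to v$ of $D$. Given $\ell$, the \emph{weight} of a vertex is $w(v)=2^{\beta\ell(v)}$, and the weight of a set is the sum over its vertices. For $1\le j\le k$, a \emph{$j$-piece} of $F_i$ is a component of the subgraph of $F_i$ induced by $\{v:\ell(v)<j\}$.

\begin{lem}\label{levels}
There is an admissible $\ell$ such that $w(V)\le(1+\eta)|V|$ and, for all $i$ and $j$, every $j$-piece of $F_i$ has weight less than $2T_j$.
\end{lem}

\begin{proof}
Write $x^+=\max(x,0)$, and choose an admissible $\ell$ that minimizes
\[
\Psi(\ell)=w(V)+\sum_{i=1}^a\sum_{j=1}^kc_j\Phi_{i,j},\qquad
\Phi_{i,j}=\sum_{Q\text{ a $j$-piece of }F_i}(w(Q)-T_j)^+.
\]
Comparison with the zero function gives $w(V)\le\Psi(\ell)\le(1+\eta)|V|$.

Suppose that a $j$-piece $Q$ of $F_i$ has $w(Q)\ge2T_j$. There is a set $X$ of at most two vertices such that every component of $Q-X$ has weight at most $w(Q)/2$. Indeed, delete a vertex of the cycle, if there is one, and then a weighted centroid of the heaviest remaining tree, if any remains. Define
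\[
\ell'(v)=\max\big(\ell(v),\ j-\dist_D(X,v)\big),
\]
where $\dist_D(X,v)$ is the directed distance from $X$ to $v$, possibly infinite. This function is admissible. At most $2a^s$ vertices are at distance $s$ from $X$, and $a2^{-\beta}\le\frac12$ since $a\ge4$. Hence the total weight grows by
\[
\delta\le\sum_{s\ge0}2a^s2^{\beta(j-s)}\le4\cdot2^{\beta j}.
\]

We pass from $\Psi(\ell)$ to $\Psi(\ell')$ in two stages. First we update the pieces and keep the old weights. Every piece is replaced by disjoint subsets of itself. The function $x\mapsto(x-T)^+$ is nondecreasing and superadditive on $[0,\infty)$, so none of the sums $\Phi$ increases. Moreover, the $j$-pieces that replace $Q$ avoid $X$, so each has weight at most $w(Q)/2$. If two or more of them are heavier than $T_j$, their total contribution is at most $w(Q)-2T_j$. Otherwise it is at most $w(Q)/2-T_j\le w(Q)-2T_j$. Since $Q$ contributed $w(Q)-T_j$, the sum $\Phi_{i,j}$ drops by at least $T_j$.

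Next we update the weights. This adds at most $\delta$ to $w(V)$ and to each of the sums $\Phi$. Altogether,
\[
\Psi(\ell')-\Psi(\ell)\le(1+\eta)\delta-c_jT_j\le8\cdot2^{\beta j}-9\cdot2^{\beta j}<0,
\]
contrary to the choice of $\ell$.
\end{proof}

\subsection{The words}
The bits of the addresses are chosen with the following form of the Beck--Fiala theorem. Its short proof is recalled in the appendix.

\begin{lem}[\cite{BF}]\label{BF}
If $u_1,\dots,u_m$ are real vectors with $\|u_i\|_1\le t$ for all $i$, then there are signs $\xi_i\in\{-1,1\}$ with $\|\sum_i\xi_iu_i\|_\infty\le2t$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{place}]
Take $F_1,\dots,F_a$ from Claim \ref{table} and $\ell$ from Lemma \ref{levels}. A vertex of positive level has weight at least $2$, so there are at most $\eta|V|\le n/2$ such vertices. Hence the set $U_0=\{u\in U:\ell(u)=0\}$ has at least $n/2$ elements.

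Every vertex starts with $a$ empty words. We perform rounds $j=k,k-1,\dots,1$. A vertex is \emph{active} in round $j$ if its level is less than $j$. The round has $a$ steps. In step $i$ we choose a bit for each $j$-piece of $F_i$, and append it to the $i$-th word of every vertex of that piece. In the end each vertex $v$ holds an address of level $\ell(v)$, which gives (2). If $uv\in E(F_i)$, then $u$ and $v$ lie in the same piece of $F_i$ as long as both are active. So their $i$-th words are comparable, which gives (1).

It remains to choose the bits so that the addresses are evenly used. Consider step $i$ of round $j$. A \emph{class} consists of all active vertices that currently hold a given tuple of words. Associate with each $j$-piece $Q$ of $F_i$ a vector that has two coordinates for every class $R$, namely $w(Q\cap R)$ and $|Q\cap R\cap U_0|$. Its $\ell_1$-norm is at most $2w(Q)<4T_j$. Choose the bits according to the signs in Lemma \ref{BF}. Then every class $R$ splits into two parts, possibly empty, and each part $R'$ satisfies
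\[
\big|w(R')-\tfrac12w(R)\big|\le4T_j,\qquad
\big||R'\cap U_0|-\tfrac12|R\cap U_0|\big|\le4T_j.
\]
Over the whole round a class splits into $2^a$ parts. In each of them, both quantities differ from a $2^{-a}$ share by at most $4T_j(1+\frac12+\frac14+\cdots)=8T_j$.

For $0\le j\le k$, consider the moment when rounds $k,\dots,j+1$ are complete. Every vertex of level at most $j$ then holds an address of level $j$. Over all addresses of level $j$, let $M_j$ be the largest total weight of the holders, and let $m_j$ be the smallest number of holders in $U_0$. We have $M_k=w(V)\le2\theta n$ and $m_k\ge n/2$, and we have just shown that
\[
M_{j-1}\le2^{-a}M_j+8T_j,\qquad m_{j-1}\ge2^{-a}m_j-8T_j.
\]
Divide by $2^{a(j-1)}$ and sum. By \eqref{constants} and \eqref{choicek},
\[
\frac{M_j}{2^{aj}}\le\frac{2\theta n}{2^{ak}}+K\le C\quad(0\le j\le k),
\qquad m_0\ge\frac n{2\cdot2^{ak}}-K\ge1.
\]
A vertex of level $j$ has weight $2^{\beta j}$. Therefore at most $M_j2^{-\beta j}\le C2^{j/2}$ vertices end with any given address of level $j$, and they can be given distinct slots. Every address $\bar x$ of level $0$ is held by a vertex of $U_0$, to which we give the slot $(\bar x,1)$. This proves (3).
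\end{proof}

\section{Edges and their Centers}\label{sec:centers}

Let $r$ and $d$ be as in Theorem \ref{main}. Write $d=a/b$ with positive integers $a\ge\max(4,r)$ and $b$, so that $b<(r-1)a$. Let $\theta=1+d$, take $C$ from Theorem \ref{place}, and let $n\ge C$, with the corresponding $k$.

\begin{defin}\label{host}
The vertices of the $r$-graph $\Gamma_0$ are the slots. Distinct slots $\sigma_1,\dots,\sigma_r$ form an edge if there are an address $\bar z$, called a \emph{center} of the edge, and integers $\alpha_1,\dots,\alpha_r\in\{0,\dots,a\}$ with sum $a+b$, such that for every $i$
\begin{enumerate}
\item $\ag(\sigma_i,\bar z)\ge\alpha_i$ and $\lev(\sigma_i)\ge\lev(\bar z)-1$;
\item if $\alpha_i=a$, then also $\lev(\sigma_i)\le\lev(\bar z)+1$.
\end{enumerate}
We denote by $Y$ the set of the $2^{ak}$ slots $(\bar x,1)$ of level $0$.
\end{defin}

\begin{claim}\label{edges}
The $r$-graph $\Gamma_0$ has $O(n^{r-1/d})$ edges.
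\end{claim}

\begin{proof}
There are $O(1)$ choices for $\alpha_1,\dots,\alpha_r$. Fix one, and fix a center of level $j$. By Claim \ref{count}, there are $O(2^{(a-\alpha_i)k}2^{j/2})$ choices for $\sigma_i$, whether or not $\alpha_i=a$. Up to a constant factor, the number of edges is therefore at most
\[
\sum_{j=0}^k2^{a(k-j)}\cdot2^{(ra-a-b)k}\cdot2^{rj/2}
=2^{(ra-b)k}\sum_{j=0}^k2^{(r/2-a)j}.
\]
The last sum is bounded since $a\ge r$, and $2^{(ra-b)k}\le n^{r-1/d}$.
\end{proof}

To embed an $r$-graph we first share out each edge among its vertices.

\begin{claim}\label{share}
Let $H$ have density at most $p/q$, where $p,q$ are positive integers. Then there are integers $y(v,e)\ge0$, for $v\in e\in E(H)$, with $\sum_{v\in e}y(v,e)=q$ for every edge $e$ and $\sum_{e\ni v}y(v,e)\le p$ for every vertex $v$.
\end{claim}

\begin{proof}
Take $q$ copies of each edge and $p$ copies of each vertex, joined by incidence. Any $m$ edges cover at least $qm/p$ vertices. By Hall's theorem, some matching covers all the copies of the edges. Let $y(v,e)$ count the copies of $e$ that are matched to copies of $v$.
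\end{proof}

\begin{prop}\label{embed}
Every $H\in\mathcal H(n,r,d)$ has an embedding into $\Gamma_0$ whose image contains $Y$.
\end{prop}

\begin{proof}
Take $y$ from Claim \ref{share} with $p=a$ and $q=b$. For every edge $e$ choose integers $y'(v,e)$, $v\in e$, with
\[
0\le y'(v,e)\le\min\big(a-y(v,e),\,a-1\big),\qquad\sum_{v\in e}y'(v,e)=a.
\]
This is possible because the upper bounds add up to at least $a$. Indeed, if $y(v,e)=0$ for two vertices of $e$, these two already contribute $2(a-1)\ge a$. Otherwise the sum is at least $ra-b-1\ge a$.

Let $B$ be the incidence graph of $H$, with vertex set $V(H)\sqcup E(H)$. It has at most $\theta n$ vertices. Put $\alpha(ve)=y(v,e)+y'(v,e)\le a$. Charging $y(v,e)$ to $v$ and $y'(v,e)$ to $e$ shows that $\alpha$ is a demand. Let $D$ have an arc $e\to v$ whenever $v\in e$, and an arc $v\to e$ whenever $y(v,e)\ge1$. Its out-degrees are at most $\max(r,a)=a$.

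Apply Theorem \ref{place} with $U=V(H)$. Then $Y\subseteq\varphi(U)$. For an edge $e$ of $H$, we check that the slots $\varphi(v)$, $v\in e$, form an edge of $\Gamma_0$. Use the address of $\varphi(e)$ as the center, and the numbers $\alpha(ve)$, whose sum is $a+b$. Condition (1) of Definition \ref{host} follows from the demand and the arcs $e\to v$. If $\alpha(ve)=a$, then $y(v,e)\ge1$, and the arc $v\to e$ gives condition (2).
\end{proof}

\begin{rem}
The hypothesis $d>1/(r-1)$ enters this construction only through the bound $y'\le a-1$. That bound ensures that a vertex, however large its degree, is required to agree fully with at most $a$ centers.
\end{rem}

\section{How many vertices does the host need?}\label{sec:span}

The host $\Gamma_0$ has $O(n)$ vertices, and all our embeddings cover the same set $Y$ of linear size. This lets us pass to exactly $n$ vertices. The next lemma is a variant of Montgomery's robustly matchable bipartite graphs \cite{Mon}.

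\begin{lem}\label{template}
For every positive integer $L$ there is $\Delta$ with the following property. Let $Y\subseteq W$ and $X$ be nonempty finite sets, with $X$ disjoint from $W$ and $|Y|\le|X|\le|W|\le L|Y|$. Then there is a bipartite graph between $W$ and $X$, of maximum degree at most $\Delta$, in which every set $U$ with $Y\subseteq U\subseteq W$ and $|U|=|X|$ has a perfect matching to $X$.
\end{lem}

\begin{proof}
There is a graph $Z$ on $Y$, with loops allowed and with degrees bounded in terms of $L$, in which neighborhoods satisfy
\begin{equation}\label{expand}
|N_Z(S)|\ge\min\Big(2L|S|,\ \big(1-\tfrac1{2L}\big)|Y|\Big)\qquad\text{for all }S\subseteq Y.
\end{equation}
To obtain it, take a bounded degree expander on $Y$ (see \cite{HLW}) and join all pairs whose distance is at most a large enough constant. Choose $\pi\colon W\cup X\to Y$ that is the identity on $Y$, maps $X$ onto $Y$, and is at most $L$-to-one on each of $W$ and $X$. Join $u\in W$ to $x\in X$ when $\pi(u)$ and $\pi(x)$ are adjacent in $Z$. The degrees are bounded in terms of $L$.

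Let $n=|X|$, and suppose that $U$ has no perfect matching to $X$. By Hall's theorem there are sets $A$ and $A'$, one in $U$ and the other in $X$, with $|A|+|A'|=n+1$ and no edge between them. Name them so that $|A|\le|A'|$. Both $U$ and $X$ are mapped onto $Y$. So every point of $N_Z(\pi(A))$ has a preimage on the side of $A'$, and no such preimage belongs to $A'$. Hence
\[
|N_Z(\pi(A))|\le n-|A'|<|A|\le L|\pi(A)|.
\]
By \eqref{expand}, the set $N_Z(\pi(A))$ misses at most $|Y|/(2L)$ points of $Y$. It is disjoint from $\pi(A')$, so $|A'|\le|Y|/2\le n/2$. This contradicts $|A'|\ge(n+1)/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $n<C$ take the complete $r$-graph. Otherwise let $W=V(\Gamma_0)$, and let $X$ be a set of $n$ new vertices. We have $|Y|=2^{ak}\le n$. Also, $n\le|W|$ by Proposition \ref{embed}, and $|W|=O(|Y|)$ by Claim \ref{count}. So Lemma \ref{template} applies with a constant $L$.

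Define an $r$-graph $\Gamma$ on $X$ whose edges are the $r$-sets that have a perfect matching, in the graph of the lemma, to some edge of $\Gamma_0$. By Claim \ref{edges},
\[
|E(\Gamma)|\le\Delta^r|E(\Gamma_0)|=O(n^{r-1/d}).
\]
Given $H\in\mathcal H(n,r,d)$, embed it into $\Gamma_0$ with image $U\supseteq Y$. Composing with a perfect matching from $U$ to $X$ embeds $H$ into $\Gamma$.
\end{proof}

\section{The perspective of adjacency labeling}\label{sec:labels}

An induced-universal graph amounts to a way of labeling vertices so that adjacency can be read off the two labels \cite{KNR}. In our scheme a vertex records its own slot and a few other slots. Each of these agrees with its own in many coordinates, and is therefore cheap to record. As in \cite{AN}, the cost of an edge may be divided between its two ends.

\begin{proof}[Proof of Theorem \ref{induced}]
Write $d=p/q$ with integers $p>q\ge2$. Let $a=pq$ and $\theta=1+d$, and take $C$ and $k$ from Theorem \ref{place}. We may assume that $n\ge C$.

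A \emph{label} is a triple $(\sigma,I,J)$, where $\sigma$ is a slot and $I,J$ are disjoint sets of slots with $|I\cup J|\le p$. We require that there be integers $0\le\alpha_\tau<a$, for $\tau\in I\cup J$, with
\[
\ag(\tau,\sigma)\ge\alpha_\tau,\qquad\lev(\tau)\ge\lev(\sigma)-1,\qquad
\sum_{\tau\in I\cup J}(a-\alpha_\tau)\le(p-q)p.
\]
By parts (1) and (3) of Claim \ref{count}, the number of labels is
\[
O\big(2^{ak}\cdot2^{(p-q)pk}\big)=O\big(2^{p^2k}\big)=O(n^d).
\]
The labels are the vertices of our host. Distinct labels $(\sigma,I,J)$ and $(\sigma',I',J')$ are adjacent if $\sigma\in I'$, or $\sigma'\in I$, or $J\cap J'\ne\emptyset$.

Let $H\in\mathcal H(n,2,d)$, and take $y$ from Claim \ref{share}. An edge $e=uv$ is \emph{owned} by $v$ if $y(v,e)=q$. It is \emph{shared} if both $y(u,e)$ and $y(v,e)$ are positive. Let $B$ arise from $H$ by subdividing every shared edge once, so that $|V(B)|\le\theta n$. Whenever $y(v,e)>0$, let $t(v,e)$ be the neighbor of $v$ in $B$ along $e$, and call it a \emph{target} of $v$. Every edge of $B$ joins $v$ to $t(v,e)$ for exactly one such pair $(v,e)$. For $e=uv$, give this edge the value
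\[
\alpha=a-(p-q)\,y(v,e)=q\,y(v,e)+p\,y(u,e)\in\{0,\dots,a-1\}.
\]
Charge $q\,y(v,e)$ to $v$ and $p\,y(u,e)$ to $t(v,e)$. The second charge is zero when $v$ owns $e$. Thus a vertex of $H$ is charged at most $qp=a$, and a subdividing vertex is charged exactly $pq=a$. So $\alpha$ is a demand. Let $D$ have an arc from every vertex of $H$ to each of its at most $p$ targets, and apply Theorem \ref{place} with $U=V(H)$.

Assign to $v\in V(H)$ the triple $(\varphi(v),I_v,J_v)$. Here $I_v$ consists of the slots of the targets of $v$ that lie in $V(H)$, and $J_v$ consists of the slots of its other targets. This triple is a label, by the theorem and since $\sum_{e\ni v}(p-q)\,y(v,e)\le(p-q)p$. As $\varphi$ is injective, distinct vertices $u,v$ receive distinct labels. For the same reason, $\varphi(u)\in I_v$ exactly when $uv$ is an edge owned by $v$, and $J_u\cap J_v\ne\emptyset$ exactly when $uv$ is a shared edge. Hence these labels induce a copy of $H$.
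\end{proof}

In other words, $n$-vertex graphs of density at most a rational $d>1$ have adjacency labels of $d\log_2n+O(1)$ bits, and this is optimal up to the additive constant.

\section{Open Questions and Remarks}

Three natural problems are not resolved by our method.
\begin{enumerate}
\item {\bf Irrational densities:} Our constants depend on the numerator of $d$. For irrational $d>1/(r-1)$, approximation from above gives $n^{r-1/d+o(1)}$ edges. Can the $o(1)$ be removed?
\item {\bf Growing densities:} We made no attempt to optimize the constants. What is their true dependence on $d$, and what happens when $d$ grows with $n$?
\item {\bf Induced hypergraphs:} The proof of Theorem \ref{induced} uses the fact that an edge has only two ends. How many vertices does an induced-universal $r$-graph for $\mathcal H(n,r,d)$ need when $r\ge3$?
\end{enumerate}

\section*{Appendix: Balancing vectors}

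\begin{proof}[Proof of Lemma \ref{BF}]
We move a point $\xi\in[-1,1]^m$, starting from $0$. An index $i$ is \emph{floating} if $|\xi_i|<1$. A coordinate $x$ is \emph{heavy} if the sum of $|u_i(x)|$ over the floating indices exceeds $t$. As long as some index is floating, the bound $\|u_i\|_1\le t$ shows that there are fewer heavy coordinates than floating indices. We can therefore move the floating variables along a line, keeping the heavy coordinates of $\sum_i\xi_iu_i$ fixed, until one more variable reaches $\pm1$. Repeat until no index is floating. Each coordinate of the sum stays zero while it is heavy. Once it is not heavy it never becomes heavy again, and it changes by at most $2t$ in total.
\end{proof}

\end{document}
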